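# The nonlinear Carleson theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the nonlinear Carleson conjecture of Muscalu, Tao and Thiele for all square-integrable potentials, on the line and on the integers. We obtain it in strong-type and variational form, together with an endpoint jump inequality. As consequences, orthonormal polynomials of a Szegő measure converge in modulus almost everywhere, and Schrödinger operators with $L^2$ potentials have bounded generalized eigenfunctions at almost every positive energy. The proof does not use Carleson's theorem.

## 1. Introduction

We treat two models of the $SU(1,1)$ nonlinear Fourier transform.

*Discrete model.* Let $\alpha\in\ell^2(\mathbb Z)$ with $|\alpha_j|<1$. For a finite interval $I\subset\mathbb Z$ and $\zeta\in\mathbb T$, put
$$G_I(\zeta)=\prod_{j\in I}\frac1{\sqrt{1-|\alpha_j|^2}}\begin{pmatrix}1&\alpha_j\zeta^j\\ \bar\alpha_j\zeta^{-j}&1\end{pmatrix},\qquad \mathcal E=\sum_j\log\frac1{1-|\alpha_j|^2},$$
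with $j$ increasing from left to right.

*Continuous model.* Let $f\in L^2(\mathbb R)$ and $\mathcal E=\|f\|_2^2$. For $x\in\mathbb R$, let $G_{[s,t)}(x)$ be the identity at $t=s$ and solve
$$\partial_tG_{[s,t)}=G_{[s,t)}\begin{pmatrix}0&f(t)e^{2ixt}\\ \overline{f(t)}e^{-2ixt}&0\end{pmatrix}.$$

In both models write
$$G_I=\begin{pmatrix}a_I&b_I\\ \bar b_I&\bar a_I\end{pmatrix},\qquad r_t=b_{[0,t)}/\bar a_{[0,t)}.$$
The sign $\int$ refers to normalized measure on $\mathbb T$ or Lebesgue measure on $\mathbb R$. The nonlinear Plancherel identity gives $\int\log|a_I|\le C\mathcal E$ for each fixed $I$. The nonlinear Carleson conjecture [MTT1] asserts that
$$\Big|\Big\{\sup_t\sqrt{\log|a_{[0,t)}|}>\lambda\Big\}\Big|\le C\mathcal E/\lambda^2,\tag{1}$$
and that $r_t$ converges almost everywhere.

### Previous results

- Christ and Kiselev [CK] proved maximal estimates and almost everywhere boundedness of eigenfunctions for $L^p$ potentials, $p<2$. Their multilinear method fails at $p=2$ [MTT2]. For $p=2$, Deift and Killip [DK] proved that the absolutely continuous spectrum persists. Boundedness of eigenfunctions remained open; see [DeK].
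- Muscalu, Tao and Thiele [MTT1] proved (1) in a Cantor group model.
- Mnatsakanyan [M] proved a weak $L^2$ bound along the times $t=2^n$, assuming $\|f\|_1\le10^{-10}$. Lacunary convergence results for $SU(2)$ are in [AMT].
- Poltoratski [P1] published an argument for the convergence of $|a_{[0,t)}|$. An error in it is reported in [M], and the later paper [P2] treats the problem as open. That paper proves convergence of $|a_{[0,t)}|$, and a weak-type bound on certain regular sets, for real $f\in L^2$ with $\sup_n\int_{2^n}^{2^{n+1}}|f|<\infty$.
- For general Szegő measures, Máté, Nevai and Totik [MNT] proved almost everywhere Cesàro convergence of $|\varphi_n|^2$. Bessonov and Denisov [BD] related ordinary convergence to the location of zeros.
- Denisov [D1, D2] disproved the stronger conjecture that also controls the phase of $a$. In fact $a_{[0,t)}$ and $b_{[0,t)}$ can diverge everywhere. He left the convergence of $r_t$ open.

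### New results

Give the unit disc $\mathbb D$ the hyperbolic metric $d(u,w)=\operatorname{artanh}\big|\frac{u-w}{1-\bar uw}\big|$. The group $SU(1,1)$ acts by Möbius isometries. Put
$$s_I=d(0,G_I0)=\operatorname{arcosh}|a_I|,$$
so that $s_{[t,t')}=d(r_t,r_{t'})$. Let $J_\delta$ be the supremum of the number of pairwise disjoint intervals $I$ with $s_I>\delta$. It is a function of the spectral variable.

**Theorem 1.** *In both models the following hold, with $C$ absolute.*

*(a) For $0<\delta\le1$, we have $\int J_\delta\le C\mathcal E/\delta^2$.*

*(b) For $\rho>1$, with the supremum over finite families of disjoint intervals,*
$$\int\sup_{\{I_i\}}\Big(\sum_i(\log|a_{I_i}|)^\rho\Big)^{1/\rho}\le C_\rho\,\mathcal E.$$
*In particular $\int\sup_I\log|a_I|\le C\mathcal E$, and (1) holds for all $\lambda>0$.*

*(c) Almost everywhere, $r_t$ converges to a point of $\mathbb D$ as $t\to\infty$. Hence $|a_{[0,t)}|$ and $|b_{[0,t)}|$ have finite limits.*

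The Krein–de Branges function $E$ of [M] satisfies $|\log|E(t,\cdot)||\le s_{[0,t)}$, up to the reflection $x\mapsto-x$. So (a) contains the main estimate of [M], now over all times and with no $L^1$ hypothesis.

Applying (a) to $\varepsilon\alpha$ and $\varepsilon\delta$ and letting $\varepsilon\to0$ gives the jump inequality for partial sums of Fourier series. This is an endpoint of the variational Carleson theorem [OSTTW] in $L^2$, and it implies Carleson's theorem [C].

**Corollary 2.** *Let $\mu$ be a probability measure on $\mathbb T$ whose absolutely continuous density satisfies $\int\log\mu'>-\infty$. Its orthonormal polynomials satisfy $|\varphi_n|^2\mu'\to1$ Lebesgue almost everywhere.*

**Theorem 3.** *(a) Let $V_0$ be real, locally integrable and $1$-periodic. Let $V$ be real with $\sum_{n\ge0}(\int_n^{n+1}|V|)^2<\infty$. For almost every $E$ in the spectrum of $-d^2/dt^2+V_0$ on $\mathbb R$, all solutions of $-u''+(V_0+V)u=Eu$ are bounded on $[0,\infty)$. In particular this holds for $V_0=0$, $V\in L^2$ and almost every $E>0$.*

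*(b) Let $a_n>0$ and $b_n\in\mathbb R$ satisfy $\sum_n((a_n-1)^2+b_n^2)<\infty$. For almost every $E\in[-2,2]$, all solutions of $a_nu_{n+1}+b_nu_n+a_{n-1}u_{n-1}=Eu_n$, $n\ge1$, are bounded.*

Section 8 proves Theorem 1(a) and the convergence of $r_n$ for $SU(2)$ nonlinear Fourier series.

### The method

We move the spectral parameter along a Brownian path from $0$ to the circle. At distance about $1/k$ from the circle, we can detect jumps on intervals of length $k$. When we detect one, we freeze the Schur recursion at its endpoints.

Freezing creates errors, but their expected square sum is controlled by $\mathcal E$ for every choice of stopping times. With a fixed probability, a jump much larger than $\delta$ forces errors of total size at least $\delta$. Cauchy–Schwarz then gives, for a constant $B$,
$$\delta^2\!\int J_{B\delta}\lesssim\mathcal E+\Big(\mathcal E\,\delta^2\!\int J_{\delta/2}\Big)^{1/2},$$
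and taking the supremum over $\delta$ closes the estimate.

Several ingredients have earlier sources. Jump counting comes from martingale theory [L], and holomorphic martingales from [V]. The freezing estimate is a stochastic version of the step-by-step sum rule [S], suggested by the entropy formula of [BD]. The localization in Section 7 follows an idea of Killip [K].

## 2. A general jump inequality

Fix a compact interval $\Gamma\subset[0,2\pi]$ of positive length and a real $\phi\in C^1(\Gamma)$ with $\phi'>0$. Put $D=\operatorname{diag}(e^{i\phi/2},e^{-i\phi/2})$. In Sections 2–4, constants depend only on $\Gamma$ and $\phi$.

Let $T_0,\dots,T_{N-1}:\Gamma\to SU(1,1)$ be $C^1$, and put $\epsilon_n=\min(1,\|T_n-D\|_{C^1})$. For an integer interval $I=[m,n)\subset[0,N)$, put
$$T_I=T_m\cdots T_{n-1},\qquad s_I=d(0,T_I0),\qquad s_I^*=\max_{Q\subset I}s_Q,$$
where $Q$ ranges over intervals. For adjacent intervals, $s_{I\cup Q}\le s_I+s_Q$. Define $J_\delta$ as before on $\Gamma$, and set $J_\delta=0$ off $\Gamma$.

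Write $\ell(w)=-\log(1-|w|^2)$. Assume there are continuous maps $M_n:\overline{\mathbb D}\times\mathbb D\to\mathbb D$ and $H_n:\overline{\mathbb D}\times\mathbb D\to\mathbb C$, holomorphic in $\mathbb D^2$, such that $M_n(e^{ix},w)=T_n(x)w$ for $x\in\Gamma$ and
$$\ell(M_n(z,w))\le\ell(w)+\operatorname{Re}H_n(z,w)\quad\text{on }\overline{\mathbb D}\times\mathbb D.\tag{2}$$
Define $F_N=0$ and $F_n(z)=M_n(z,F_{n+1}(z))$, and set
$$\mathcal E_*=\max\Big(\sum_n\epsilon_n^2,\ \sum_n\operatorname{Re}H_n(0,F_{n+1}(0))\Big).$$

**Theorem 4.** *For $0<\delta\le1$, we have $\int_\Gamma J_\delta\,dx\lesssim\mathcal E_*/\delta^2$.*

The discrete model with $\alpha$ supported in $[0,N)$ is the case $\Gamma=[0,2\pi]$, $\phi(x)=x$ and
$$T_n=\frac1{\sqrt{1-|\alpha_n|^2}}\begin{pmatrix}1&\alpha_n\\ \bar\alpha_n&1\end{pmatrix}D,\qquad M_n(z,w)=\frac{\alpha_n+zw}{1+\bar\alpha_nzw}.$$
Indeed $G_{[m,n)}(e^{ix})=D^mT_{[m,n)}D^{-n}$, so the two definitions of $s_I$ agree. Since
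$$1-|M_n|^2=\frac{(1-|\alpha_n|^2)(1-|zw|^2)}{|1+\bar\alpha_nzw|^2},$$
condition (2) holds with $H_n=\ell(\alpha_n)+2\log(1+\bar\alpha_nzw)$. Also $\epsilon_n\lesssim|\alpha_n|$. Hence $\mathcal E_*\lesssim\mathcal E$.

Return to the general setting and fix $0<\delta\le\delta_0$, where $\delta_0\le1/10$ is a small constant. Call a site $n$ *heavy* if $\epsilon_n>\delta/2$. Every other site has $s_{\{n\}}\le\delta$. Call $I$ *critical at* $y\in\Gamma$ if it contains no heavy site and $\delta<s_I^*(y)\le2\delta$.

**Lemma 5.** *There are constants $c\in(0,1]$ and $A\ge1$ with the following property. If $I$ is critical at $y$ and $k=|I|$, there is an interval $\gamma\subset\Gamma$ of length $c/k$ containing $y$ such that:*

*(i) $\delta/2<s_I^*\le3\delta$ on $\gamma$;*

*(ii) if $u,v\in\mathbb D$ and $\max(d(0,u),d(0,v))>A\delta$, then $d(u,T_I(x)v)>2\delta$ on a subset of $\gamma$ of measure at least $|\gamma|/2$.*

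*Proof.* Consider a point where $s_I^*\le3\delta$. There every $T_Q$ with $Q\subset I$ is within $O(\delta)$ of a diagonal unitary matrix. Also $T_j'T_j^{-1}=D'D^{-1}+O(\delta)$ for $j\in I$. So for $Q=[m,n)\subset I$,
$$T_Q'T_Q^{-1}=\sum_{j\in Q}T_{[m,j)}\,T_j'T_j^{-1}\,T_{[m,j)}^{-1}=|Q|\,D'D^{-1}+O(k\delta).$$
Therefore
$$(D^{-|Q|}T_Q)'=O(k\delta).\tag{3}$$
The off-diagonal entries of $D^{-|Q|}T_Q$ have modulus $\sinh s_Q$. Thus $s_I^*$ is $O(k\delta)$-Lipschitz on any interval where it is at most $3\delta$. For small $c$, (i) follows by continuity. We also require $c\max\phi'\le1$.

For (ii), suppose $d(u,T_I(x)v)\le2\delta$ on more than half of $\gamma$. Choose two such points with $x_2-x_1\ge c/(2k)$, and put $g=T_I(x_2)T_I(x_1)^{-1}$. Then $|gu-u|\le d(gu,u)\le4\delta$.

By (3), $g=D(x_2)^kD(x_1)^{-k}+O(\delta)$. Hence $gu=e^{i\vartheta}u+O(\delta)$, where $\vartheta=k(\phi(x_2)-\phi(x_1))$ satisfies $1\lesssim\vartheta\le1$. It follows that $|u|\lesssim\delta$, so $d(0,u)\lesssim\delta$ if $\delta_0$ is small. Finally $d(0,v)\le d(0,u)+5\delta$ by (i). This proves (ii) for large $A$. ∎

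## 3. Selecting intervals along a Brownian path

Let $Z_t$ be planar Brownian motion from $0$, stopped at its exit time $\tau$ from $\mathbb D$, with filtration $(\mathcal F_t)$. Write $Z_\tau=e^{iX}$, so that $X$ is uniform on $[0,2\pi)$. Inside expectations, $J_\delta$ means $J_\delta(X)$. Distances between angles are taken modulo $2\pi$.

Let $\tau_k$ be the first time that $|Z_t|=1-\frac1{2k}$, and let $X_k=\arg Z_{\tau_k}$. The angle $X-X_k$ is independent of $\mathcal F_{\tau_k}$, and its density is the Poisson kernel at radius $1-\frac1{2k}$. Since $X_k$ is uniform, $X-X_k$ is also independent of $X$. So there is an absolute constant $R$ with
$$\mathbb P\big(|X-X_k|>R/k\ \big|\ X\big)\le\tfrac14.\tag{4}$$
Moreover,
$$\text{given }\mathcal F_{\tau_k},\text{ the density of }X\text{ is }\gtrsim k\text{ within distance }(R+1)/k\text{ of }X_k.\tag{5}$$

**Selection at level $\delta$ with cap $L\in\mathbb N$.** For $k=1,\dots,N$, at time $\tau_k$, scan the intervals $I\subset[0,N)$ of length $k$ from left to right. Select $I$ if all of the following hold:

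- $I$ is critical at some $y\in\Gamma$ with $|y-X_k|\le R/k$;
- $I$ is disjoint from all intervals selected before it;
- fewer than $L$ intervals have been selected so far.

Let $\nu$ be the number of selected intervals. If $[m,n)$ is selected, call $m$ and $n$ *cuts*. Let $\sigma_n$ be the time when $n$ first becomes a cut, with $\sigma_n=\tau$ if it never does. These are stopping times.

By Lemma 5(i) and (5), for each $I$,
$$\mathbb P(I\text{ selected})\lesssim\mathbb P\big(I\text{ selected},\ X\in\Gamma,\ s_I^*(X)>\delta/2\big).$$
The selected intervals are disjoint, so summing over $I$ gives
$$\mathbb E\nu\lesssim\mathbb E\min(J_{\delta/2},L).\tag{6}$$

Fix a power of two $B\ge2A+6$.

**Proposition 6.** *For $0\le n\le N$, let $u_n\in\mathbb D$ be $\mathcal F_{\sigma_n}$-measurable, and let $e_n\ge0$ be a random variable that vanishes unless $n$ is a cut. Let $\Omega$ be an event. Suppose that on $\Omega\cap\{X\in\Gamma\}$, all cuts $p<q$ satisfy*
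$$d\big(u_p,T_{[p,q)}(X)u_q\big)\le\delta+\sum_{p\le n<q}e_n.\tag{7}$$
*Let $h$ be the number of heavy sites and $Y=\mathbb E\sum_n\min(1,e_n/\delta)^2$. Then for integers $1\le K\le L$,*
$$\mathbb E\min(J_{B\delta},K)\lesssim h+Y+\sqrt{Y\,\mathbb E\nu}+L\,\mathbb P(\Omega^c)+K\,\mathbb P(\nu=L).$$

*Proof. Step 1: few cuts carry large values.* Call a selected interval $I=[m,n)$ *bad* if $\max(d(0,u_m),d(0,u_n))>A\delta$. Let $\nu_{\rm bad}$ count these intervals.

If $I$ is selected, then $\sigma_m,\sigma_n\le\tau_{|I|}$, so $u_m$ and $u_n$ are known at time $\tau_{|I|}$. Lemma 5(ii) and (5) give
$$\mathbb P(I\text{ bad})\lesssim\mathbb P\big(I\text{ selected},\ X\in\Gamma,\ d(u_m,T_I(X)u_n)>2\delta\big).$$
The only cut in a selected $[m,n)$ is $m$. By (7), on the last event either $\Omega$ fails or $e_m>\delta$. Summing over $I$,
$$\mathbb E\nu_{\rm bad}\lesssim L\,\mathbb P(\Omega^c)+Y.\tag{8}$$

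*Step 2: large jumps are likely to be seen.* For each $x\in\Gamma$, choose $\min(J_{B\delta}(x),K)$ disjoint intervals $Q$ with $s_Q(x)>B\delta$. Take the first such family in a fixed enumeration, so that the choice is measurable. Discard those containing a heavy site. At most $h$ are discarded.

For a remaining $Q=[m,n)$, let $I_1=[m,m')$ and $I_2=[n',n)$ be its shortest initial and final segments with $s^*(x)>\delta$. Adding one site of $Q$ increases $s^*$ by at most $\delta$, so both segments are critical at $x$. Also $m'<n'$, since otherwise $s_Q(x)\le4\delta$.

Now put $x=X$. Call $Q$ *seen* if $|X-X_{|I_i|}|\le R/|I_i|$ for $i=1,2$. By (4), this has probability at least $1/2$ given $X$. So the number $\nu_{\rm seen}$ of seen intervals satisfies
$$\mathbb E\min(J_{B\delta},K)\le h+2\,\mathbb E\nu_{\rm seen}.\tag{9}$$

*Step 3: seen jumps force errors.* Work on $\Omega\cap\{\nu<L\}$, and let $Q$ be seen. By the selection rule, each $I_i$ meets a selected interval no longer than itself. Hence there are cuts $p\in[m,m']$ and $q\in[n',n]$.

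If neither is an endpoint of a bad interval, then
$$(B-4)\delta<s_{[p,q)}(X)\le d(0,u_p)+d(u_p,T_{[p,q)}(X)u_q)+d(u_q,0)\le(2A+1)\delta+\sum_{j\in Q}e_j.$$
In that case $\sum_{j\in Q}\min(1,e_j/\delta)\ge1$. Each cut belongs to at most two of the closed intervals $[m,n]$. Therefore
$$\nu_{\rm seen}\le4\nu_{\rm bad}+\sum_j\min(1,e_j/\delta).$$
The sum has at most $2\nu$ nonzero terms, so its expectation is at most $\sqrt{2Y\,\mathbb E\nu}$. Outside $\Omega\cap\{\nu<L\}$, use $\nu_{\rm seen}\le K$. Now (8) and (9) finish the proof. ∎

## 4. Freezing, and the proof of Theorem 4

A *holomorphic martingale* is a bounded process of the form $w(0)+\int_0^t\xi\,dZ$ with $\xi$ predictable. This class is closed under stopping. By Itô's formula and $(dZ)^2=0$, a bounded holomorphic function of finitely many such processes is again one. For functions that are only continuous up to $|z|=1$, apply this before time $\tau$ and pass to the limit.

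Let $w$ be a holomorphic martingale with values in a compact subset of $\mathbb D$, and let $\sigma\le\sigma'$ be stopping times. Then
$$\mathbb E\log\cosh^2d(w(\sigma),w(\sigma'))=\mathbb E\,\ell(w(\sigma'))-\mathbb E\,\ell(w(\sigma)).\tag{10}$$
To see this, use the identity
$$\log\cosh^2d(u,v)=\ell(u)+\ell(v)+\log|1-\bar uv|^2$$
with $u=w(\sigma)$ and $v=w(\sigma')$. The last term is harmonic in $v$, so its conditional expectation given $\mathcal F_\sigma$ is $-2\ell(u)$.

**Lemma 7 (freezing).** *Let $\sigma_0,\dots,\sigma_N\le\tau$ be any stopping times. Define $w_N=0$ and, for $n=N-1,\dots,0$,*
$$w_n(t)=M_n\big(Z_t,\ w_{n+1}(t\wedge\sigma_{n+1})\big).$$
*Put $u_n=w_n(\sigma_n)$ and $e_n=d(u_n,w_n(\tau))$. Then $\mathbb E\sum_n\log\cosh^2e_n\le\mathcal E_*$.*

*Proof.* By downward induction, $w_n$ is a holomorphic martingale with values in a compact subset of $\mathbb D$, and $w_n(0)=F_n(0)$. The process $H_n(Z_t,w_{n+1}(t\wedge\sigma_{n+1}))$ is also a bounded martingale. By (10) and (2), for $n<N$,
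$$\begin{aligned}\mathbb E\log\cosh^2e_n&=\mathbb E\,\ell(w_n(\tau))-\mathbb E\,\ell(u_n)\\&\le\mathbb E\,\ell(u_{n+1})-\mathbb E\,\ell(u_n)+\operatorname{Re}H_n(0,F_{n+1}(0)).\end{aligned}$$
Sum over $n$, using $u_N=0$, $e_N=0$ and $\ell\ge0$. ∎

*Proof of Theorem 4.* Let $\delta\le\delta_0$. Run the selection with $K=L=N+1$, so that the cap is never reached. Apply Lemma 7 to the resulting stopping times.

If $n$ is not a cut, then $\sigma_n=\tau$ and $e_n=0$. If $X\in\Gamma$, then $e_n=d(u_n,T_n(X)u_{n+1})$ for $n<N$. The $T_n(X)$ are isometries, so (7) holds with $\Omega$ the whole space.

We have $h\le4\mathcal E_*/\delta^2$. Since $\min(e,1)^2\lesssim\log\cosh^2e$, also $Y\lesssim\mathcal E_*/\delta^2$. Proposition 6 and (6) give
$$\delta^2\,\mathbb EJ_{B\delta}\lesssim\mathcal E_*+\big(\mathcal E_*\,\delta^2\,\mathbb EJ_{\delta/2}\big)^{1/2}.$$
Let $\Theta=\sup_{0<\delta\le B\delta_0}\delta^2\,\mathbb EJ_\delta$. It is finite because $J_\delta\le N$. We have shown that $\Theta\lesssim\mathcal E_*+\sqrt{\mathcal E_*\Theta}$, so $\Theta\lesssim\mathcal E_*$. The remaining $\delta\le1$ follow by monotonicity. ∎

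## 5. Summing over thresholds

This section is needed only for Theorem 1(b). Consider the discrete model with $\alpha$ supported in $[0,N)$, and put
$$\Sigma(K)=\sum_{\delta\in\{1,\frac12,\frac14,\dots\}}\delta^2\,\mathbb E\min(J_\delta,K).$$

**Proposition 8.** *For all integers $K\ge1$, we have $\Sigma(K)\lesssim\mathcal E\log(2K)$.*

Each term is $O(\mathcal E)$ by Theorem 4. To sum the terms we let many thresholds share one freezing process, releasing the frozen sites when a larger threshold becomes relevant.

*Proof. Step 1: preliminaries.* Let $\tau^*$ be the first time that $\max_n|F_n(Z_t)|\ge1/4$, with $\tau^*=\infty$ if there is none. The function $(\max_n|F_n|-1/8)_+$ is subharmonic. On the circle it is at most $J_{1/8}$, because $|F_n|=\tanh s_{[n,N)}$ there. Doob's inequality and Theorem 4 give
$$\mathbb P(\tau^*\le\tau)\lesssim\mathcal E.\tag{11}$$

Put $\psi_v(u)=(v+u)/(1+\bar vu)$ and $g_{v,w}=\psi_v\circ\psi_w^{-1}$. This isometry sends $w$ to $v$, depends smoothly on $(v,w)$, and is the identity when $v=w$. So for an absolute $C_0\ge1$,
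$$d(g_{v,w}(u),u)\le C_0\,d(v,w)\qquad(|u|,|v|,|w|\le\tfrac12).\tag{12}$$

Fix an integer $L\ge K$ and a power of two $\Lambda\in[3C_0L,6C_0L)$. Take dyadic numbers $\delta_1<\dots<\delta_{m+1}\le\delta_0$ with $\delta_{j+1}=\Lambda\delta_j$. For each $j\le m$, run the selection at level $\delta_j$ with cap $L$, all on the same Brownian path. Denote the resulting counts and times by $\nu_j$ and $\sigma_n^j$. Put
$$\mathcal V=\sum_{j\le m}\delta_j^2\,\mathbb E\nu_j.$$

*Step 2: the process.* Each site $0\le n\le N$ carries a map $g_n:\mathbb D\to\mathbb D$, initially the identity. At time $t$ the current maps determine
$$w_N=0,\qquad v_n=g_n(w_n),\qquad w_n=M_n(Z_t,v_{n+1}),\qquad\Delta=\sum_nd(v_n,w_n).$$
There are $m$ stages, and stage $j$ begins at time $t_{j-1}$, where $t_0=0$. At its beginning, each $g_n$ is reset to $g_{v_n,w_n}$, using the current values. At time $\sigma_n^j$, if the stage is still running, $g_n$ is replaced by the constant map with the current value $v_n$.

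The stage ends at the first time $t=t_j\ge t_{j-1}$ at which $t=\tau$ or one of the following holds:

1. $t\ge\tau^*$;
2. some level $\delta_i$ with $j<i\le m$ has selected an interval by time $t$;
3. $\Delta(t)\ge\delta_{j+1}/C_0$.

Rule 2 ensures that $t_{j-1}\le\sigma_n^j$ for all $n$.

No replacement changes any current value, so all the processes are continuous. Hence $\Delta\le\delta_{j+1}/C_0\le1/10$ throughout stage $j$. By the Schwarz–Pick lemma, $v_n$ and $w_n$ are within distance $\Delta$ of $F_n(Z_t)$. If $\tau^*>0$, rule 1 therefore keeps them in $\{|u|\le1/2\}$. If $\tau^*=0$, all stages end at time $0$ with $v_n=w_n$, and (13) and (14) below are trivial.

Between consecutive replacements, $v_n$ and $w_n$ are holomorphic functions of $Z_t$ with parameters known at the earlier time. Stopped at $t_m$, they are thus holomorphic martingales.

Put
$$u_n^j=v_n(\sigma_n^j\wedge t_j)=v_n(t_j),\qquad e_n^j=d\big(w_n(\sigma_n^j\wedge t_j),w_n(t_j)\big).$$
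Then $u_n^j$ is $\mathcal F_{\sigma_n^j}$-measurable, and $e_n^j=0$ unless $n$ is a cut at level $\delta_j$. By (12),
$$d(v_n(t_j),w_n(t_j))\le C_0\,d(v_n(t_{j-1}),w_n(t_{j-1}))+e_n^j.\tag{13}$$
The first terms on the right sum to $C_0\Delta(t_{j-1})\le\delta_j$. So (7) holds at level $\delta_j$ on the event $\Omega_j=\{t_j=\tau\}$.

*Step 3: the total error.* Apply (10) to both $w_n$ and $v_n$ on the time intervals $[t_{j-1},\sigma_n^j\wedge t_j]$ and $[\sigma_n^j\wedge t_j,t_j]$. On the first, $v_n$ is the image of $w_n$ under a fixed isometry. On the second, $v_n$ is constant. Summing over $j$ and subtracting,
$$\mathbb E\sum_j\log\cosh^2e_n^j=\mathbb E\,\ell(w_n(t_m))-\mathbb E\,\ell(v_n(t_m)).$$
As in Lemma 7, (2) gives $\mathbb E\,\ell(w_n(t_m))\le\mathbb E\,\ell(v_{n+1}(t_m))+\ell(\alpha_n)$. Sum over $n$. Since $e_n^j\le2$, we obtain
$$\mathbb E\sum_{j,n}(e_n^j)^2\lesssim\mathcal E.\tag{14}$$

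*Step 4: the exceptional events.* Outside $\Omega_j$, one of rules 1–3 holds at time $t_j$.

- Rule 1 has probability $O(\mathcal E)$, by (11).
- Rule 2 has probability at most $\sum_{i>j}\mathbb E\nu_i$.
- Under rule 3, (13) gives $\sum_ne_n^j\ge2L\delta_j$. At most $2L$ terms are nonzero, so $\sum_n(e_n^j)^2\ge2L\delta_j^2$.

Also $L\sum_{j<i}\delta_j^2\le\delta_i^2/L$ for $i\le m+1$. Together with (14), these facts give
$$L\sum_{j\le m}\delta_j^2\,\mathbb P(\Omega_j^c)\lesssim\mathcal E+\mathcal V/L.\tag{15}$$

*Step 5: summation.* Apply Proposition 6 at each level, multiply by $\delta_j^2$, and sum. The heavy sites contribute $\sum_n\sum_{j:\,\delta_j<2\epsilon_n}\delta_j^2\lesssim\mathcal E$. Using (14), (15), Cauchy–Schwarz and $\mathbb P(\nu_j=L)\le\mathbb E\nu_j/L$, we get
$$\sum_{j\le m}\delta_j^2\,\mathbb E\min(J_{B\delta_j},K)\lesssim\mathcal E+\sqrt{\mathcal E\mathcal V}+\frac KL\mathcal V.$$
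By (6), $\mathcal V\lesssim\sum_{j\le m}\delta_j^2\,\mathbb E\min(J_{\delta_j/2},L)$. These bounds do not depend on $m$, so they extend to infinite progressions.

The dyadic numbers $\delta\le\delta_0/\Lambda$ form $\log_2\Lambda$ progressions of ratio $\Lambda$. They account for all but $O(\log 2L)$ terms of $\Sigma(K)$, and Theorem 4 bounds the rest. Hence, with $C_1$ absolute,
$$\Sigma(K)\le C_1\Big(\mathcal E\log(2L)+\sqrt{\mathcal E\log(2L)\,\Sigma(L)}+\frac KL\Sigma(L)\Big).$$
Take $L=2^iK$, where $i$ is fixed with $C_1(i+1)2^{-i}\le1/2$. Then $\log(2L)\le(i+1)\log(2K)$. The quantity $\Theta=\sup_K\Sigma(K)/\log(2K)$ is finite because $J_\delta\le N$, and it satisfies
$$\Theta\le C\big(\mathcal E+\sqrt{\mathcal E\Theta}\big)+\Theta/2.$$
So $\Theta\lesssim\mathcal E$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

**Parts (a) and (b), discrete model.** By translation and monotone convergence, we may assume $\alpha$ is supported in $[0,N)$. Part (a) is then Theorem 4.

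For (b), note that $\log|a_I|=\log\cosh s_I\le\min(s_I^2,s_I)$. Let the $I_i$ be disjoint. Those with $s_{I_i}\le1$ contribute at most
$$\Big(\sum_\delta(2\delta)^{2\rho}J_\delta\Big)^{1/\rho}\le4\sum_\delta\delta^2J_\delta^{1/\rho}\le8\sum_{l\ge0}2^{-l(1-1/\rho)}\sum_\delta\delta^2\min(J_\delta,2^l),$$
where $\delta\le1$ is dyadic. By Proposition 8, the right side has integral at most $C_\rho\mathcal E$.

If $s_I>1$, split $I$ from the left into successive shortest pieces with $s>1$, followed by a remainder with $s\le1$. There is at least one piece, and a piece with last site $n$ has $s\le1+s_{\{n\}}$. Thus
$$\sum_{i:\,s_{I_i}>1}s_{I_i}\le3J_1+\sum_{n:\,s_{\{n\}}>1}\operatorname{artanh}|\alpha_n|\le3J_1+C\mathcal E.$$
Integrating and using (a) proves (b).

**Parts (a) and (b), continuous model.** For $h=2^{-j}$, put $\alpha_n=\int_{nh}^{(n+1)h}f$ and $\zeta=e^{2ihx}$. Then $\sum|\alpha_n|^2\le h\|f\|_2^2$, so the discrete energy is at most $2h\|f\|_2^2$ for small $h$. Normalized measure on $\mathbb T$ becomes $h\,dx/\pi$ on $|x|\le\pi/(2h)$.

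Put $\mu_n=\int_{nh}^{(n+1)h}|f|\le\sqrt h\|f\|_2$. The $n$th discrete factor differs from $G_{[nh,(n+1)h)}(x)$ by $O(\mu_n^2+h|x|\mu_n)$, and both have norm at most $e^{C\mu_n}$. So the discrete products converge to $G_I(x)$ for every $x$ and every bounded $I$ with dyadic rational endpoints. By continuity, such intervals suffice in (a) and (b). Fatou's lemma gives both estimates.

**Part (c).** By (a), almost everywhere $J_{1/k}<\infty$ for all $k$. Since $d(r_t,r_{t'})=s_{[t,t')}$, the path $r_t$ is then Cauchy in the complete space $(\mathbb D,d)$. Finally $|a_{[0,t)}|^{-2}=1-|r_t|^2$ and $|b|^2=|a|^2-1$. ∎

**Proof of Corollary 2.** We use the following standard facts [S, Chapters 1–3]. The Verblunsky coefficients $(\alpha_n)_{n\ge0}$ of $\mu$ are square summable (Szegő's theorem). They are the Schur parameters of a Schur function $F$ satisfying $\mu'=(1-|F|^2)/|1-\zeta F|^2$ almost everywhere (Geronimus' theorem). The Schur approximants of $F$, which are our $r_n$, converge to $F$ locally uniformly in $\mathbb D$.

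Since $|r_n|\le1$, they also converge weakly on $\mathbb T$. So the limit in Theorem 1(c) equals $F$. The Szegő recursion reads
$$(\zeta\varphi_n,-\varphi_n^*)=(\zeta,-1)\,G_{[0,n)}\operatorname{diag}(\zeta^n,1).$$
Hence, almost everywhere,
$$|\varphi_n|^2=|\varphi_n^*|^2=\frac{|1-\zeta r_n|^2}{1-|r_n|^2}\longrightarrow\frac1{\mu'}.\qquad∎$$

## 7. Schrödinger and Jacobi operators

**Theorem 9.** *Let $U\subset\mathbb C$ be an open disc centered on the real axis. Let $S,S_0,S_1,\ldots:U\to SL(2,\mathbb C)$ be holomorphic, and real on $U\cap\mathbb R$. Suppose that $\operatorname{tr}S$ is nonconstant and that $\eta_n=\sup_U\|S_n-S\|$ is square summable. Then $\sup_n\|S_n(E)\cdots S_0(E)\|<\infty$ for almost every real $E\in U$ with $|\operatorname{tr}S(E)|<2$.*

*Proof.* Apart from a countable set, each such energy $E_0$ has $(\operatorname{tr}S)'(E_0)\ne0$. It suffices to work near such an $E_0$. After fixing a neighborhood, we may discard finitely many factors and assume that all $\eta_n$ are small. Write $g^\#(E)=\overline{g(\bar E)}$, entrywise for vectors.

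*Conjugation.* Near $E_0$, the matrix $S^{-1}$ has distinct eigenvalues $e^{\pm i\phi/2}$, where $\phi$ is holomorphic and real on the real axis. Choose the sign so that $\phi'(E_0)>0$. Let $\xi$ be a nonvanishing holomorphic eigenvector for $e^{i\phi/2}$, and let $P$ have columns $\xi,\xi^\#$. Then $P^{-1}S^{-1}P=D=\operatorname{diag}(e^{i\phi/2},e^{-i\phi/2})$, and
$$T_n:=P^{-1}S_n^{-1}P=\begin{pmatrix}a&b\\ b^\#&a^\#\end{pmatrix}D.$$
Here $a-1$, $b$ and their derivatives are $O(\eta_n)$, and $T_n\in SU(1,1)$ for real $E$. The Möbius action of $T_n$ is
$$M_n(E,w)=\frac{\beta+\theta w}{1+\beta^\#\theta w},\qquad\beta=\frac b{a^\#},\qquad\theta=e^{i\phi}\frac a{a^\#}.$$

*Verification of (2).* Let $W$ be the upper half of a small disc centered at $E_0$, and write $y=\operatorname{Im}E$. On $\overline W$, for some $c_1>0$,
$$|\beta|+|\beta^\#|\lesssim\eta_n,\qquad|\beta^\#-\bar\beta|\lesssim\eta_ny,\qquad|\theta|^2\le1-c_1y.$$
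Therefore, for $w\in\mathbb D$,
$$\begin{aligned}|1+\beta^\#\theta w|^2-|\beta+\theta w|^2&\ge(1-|\beta|^2)(1-|\theta w|^2)-C\eta_ny|w|\\&\ge(1-|\beta|^2)(1-|w|^2)+y|w|\big(\tfrac{c_1}2|w|-C\eta_n\big).\end{aligned}$$
The last term is negative only when $|w|<2C\eta_n/c_1\le1/2$, and it is then $O(\eta_n^2)$. So the whole expression is at least $(1-C'\eta_n^2)(1-|w|^2)$. Hence $M_n$ maps $\overline W\times\mathbb D$ into $\mathbb D$, and (2) holds there with
$$H_n=2C'\eta_n^2+2\log(1+\beta^\#\theta w).$$

*Conclusion.* Substitute $E=\chi(z)$, where $\chi:\mathbb D\to W$ is conformal and $\chi(1)$ is not real. Let $\Gamma$ correspond to the middle half of the diameter of $W$. By Schwarz reflection, $x\mapsto\phi(\chi(e^{ix}))$ is smooth on $\Gamma$ with positive derivative. We are now in the setting of Section 2, with $\epsilon_n\lesssim\eta_n$.

Since $\operatorname{Im}\chi(0)>0$, there is $\kappa<1$ with $|F_n(0)|\le\kappa|F_{n+1}(0)|+C\eta_n$. Hence $\sum|F_n(0)|^2\lesssim\sum\eta_n^2$, and
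$$\mathcal E_*\lesssim\sum_n\big(\eta_n^2+\eta_n|F_{n+1}(0)|\big)\lesssim\sum_n\eta_n^2$$
uniformly in $N$.

By Theorem 4 and monotone convergence, the infinite sequence has $J_1<\infty$ almost everywhere on $\Gamma$. As $s_{\{n\}}\le1$, the splitting in Section 6 gives $s_{[0,n)}\le2J_1+1$. Finally,
$$\|T_{[0,n)}\|=e^{s_{[0,n)}},\qquad T_{[0,n)}=P^{-1}(S_{n-1}\cdots S_0)^{-1}P,$$
and inversion preserves the norm in $SL(2,\mathbb C)$. ∎

*Proof of Theorem 3.* For (a), let $S_n(E)$ be the transfer matrix of $V_0+V$ across $[n,n+1]$, and let $S(E)$ be that of $V_0$. On each bounded disc, Grönwall's inequality gives $\eta_n\lesssim\int_n^{n+1}|V|$. The discriminant $\operatorname{tr}S$ is a nonconstant entire function, and the periodic spectrum is $\{E\in\mathbb R:|\operatorname{tr}S(E)|\le2\}$. Theorem 9 bounds $(u,u')$ at the integers, and Grönwall's inequality bounds it in between.

For (b), the matrix
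$$S_n(E)=\frac1{a_n}\begin{pmatrix}E-b_n&-1\\ a_n^2&0\end{pmatrix}$$
sends $(u_n,a_{n-1}u_{n-1})^T$ to $(u_{n+1},a_nu_n)^T$. Apply Theorem 9 with $S$ the matrix for $a_n=1$, $b_n=0$, whose trace is $E$. ∎

## 8. The group $SU(2)$

For any $\alpha\in\ell^2(\mathbb Z)$, define $G_I$ using the factors
$$\frac1{\sqrt{1+|\alpha_j|^2}}\begin{pmatrix}1&\alpha_j\zeta^j\\-\bar\alpha_j\zeta^{-j}&1\end{pmatrix},$$
and let $(a_I,b_I)$ be its first row. Put $\mathcal E=\sum\log(1+|\alpha_j|^2)$. Replace $\mathbb D$ by the Riemann sphere with the metric $d(u,w)=\arctan\big|\frac{u-w}{1+\bar uw}\big|$. Then $s_I=\arcsin|b_I|$.

**Theorem 10.** *In this model, $\int J_\delta\le C\mathcal E/\delta^2$ for $0<\delta\le1$. Hence $b_{[0,n)}/\bar a_{[0,n)}$ converges on the sphere almost everywhere.*

*Proof.* Again assume $\alpha$ is supported in $[0,N)$, and define $T_n$ as in Section 2 using the new factors. Then $\sum\epsilon_n^2\lesssim\mathcal E$. Two changes to Sections 2–4 are needed.

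*Fixed points.* Rotations now fix both $0$ and $\infty$. The proof of Lemma 5 gives (i) unchanged, and gives (ii) with distance to $\{0,\infty\}$ in place of distance to $0$. Define bad intervals accordingly.

In Step 2 of Proposition 6, shrink each remaining $Q$ to a minimal subinterval with $s_Q>B\delta$. Then $s_Q^*\le(B+1)\delta\le\pi/4$ for small $\delta_0$. For $o,o'\in\{0,\infty\}$, the distance $d(o,T_{[p,q)}o')$ equals $s_{[p,q)}$ or $\pi/2-s_{[p,q)}$, so it is at least $s_{[p,q)}$. Step 3 therefore holds as before.

*Freezing.* Use vectors. Put $W_N=(0,1)^T$ and
$$W_n(t)=\frac1{\sqrt{1+|\alpha_n|^2}}\begin{pmatrix}Z_t&\alpha_n\\-\bar\alpha_nZ_t&1\end{pmatrix}W_{n+1}(t\wedge\sigma_{n+1}),\qquad U_n=W_n(\sigma_n).$$
The coordinates of $W_n$ are holomorphic martingales, and $|W_n(\tau)|=|U_{n+1}|$. By subharmonicity, every holomorphic martingale $w$ satisfies $\mathbb E\log|w(\sigma')|\ge\mathbb E\log|w(\sigma)|$ for $\sigma\le\sigma'$.

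The second coordinate of $W_n(0)$ is $\prod_{j\ge n}(1+|\alpha_j|^2)^{-1/2}$. Hence $\mathbb E\log|U_n|\ge-\mathcal E/2$, and in particular $U_n\ne0$ almost surely.

Let $u_n$ be the ratio of the first coordinate of $U_n$ to the second. Put $e_n=d(u_n,T_n(X)u_{n+1})$ for $n<N$, and $e_N=0$. Then $e_n$ vanishes unless $n$ is a cut, and
$$|\langle W_n(\tau),U_n\rangle|=|U_{n+1}|\,|U_n|\cos e_n.$$
Apply the subharmonicity inequality to $\langle W_n(t),U_n\rangle$ for $t\ge\sigma_n$. It gives
$$\mathbb E\log\frac1{\cos e_n}\le\mathbb E\log|U_{n+1}|-\mathbb E\log|U_n|.$$
Summing and using $\log(1/\cos e)\ge e^2/2$ yields $\mathbb E\sum e_n^2\le\mathcal E$. This replaces Lemma 7, and the proofs of Theorem 4 and Theorem 1(c) now apply. ∎
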